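\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}{Question}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\FP}{\mathrm{FP}}

\numberwithin{equation}{section}

\title{A residually finite group with Kazhdan's property in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an infinite residually finite group whose cohomology with coefficients in any unitary representation vanishes in every positive degree. It is hereditarily just-infinite and of type $\FP_\infty$ over $\Q$, and its finite quotients have a uniform spectral gap in each positive degree. The group is generated by the elementary $3\times 3$ matrices over an explicit self-similar algebra.
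\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group. By the Delorme--Guichardet theorem, $G$ has \textit{Kazhdan's property (T)} if and only if $H^1(G;V)=0$ for every unitary representation $V$; see \cite{BHV}. Following Bader and Sauer \cite{BS1}, we say that $G$ has \textit{property $[T_n]$} if
$$H^q(G;V)=0\quad\text{for all }1\le q\le n\text{ and all unitary representations }V,$$
and \textit{property $(T_n)$} if this holds whenever $V$ has no non-zero invariant vector. We say that $G$ has \textit{property $[T_\infty]$} if it has $[T_n]$ for every $n$. The usual setting for these properties is the class of groups of \textit{type $\FP_\infty(\Q)$}, those for which the trivial module $\Q$ has a resolution by finitely generated free $\Q G$-modules. For such groups they can be expressed as spectral gaps of Laplace operators \cite{BN,BS2}.

Vanishing theorems in higher degrees go back to Garland \cite{Garland}. They were extended to groups acting on more general buildings by Dymara and Januszkiewicz \cite{DJ}, and applied to stability problems by De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT}. Bader and Sauer showed that a lattice in a simple group of rank $r$ over a local field of characteristic zero has $(T_{r-1})$; see \cite[Theorem 1]{BS2} and the history given there. Twin building lattices are treated by Marchionna \cite{Marchionna}. In all these results the range of degrees is finite for each given group, and it is noted in \cite{BS2} that few examples are known besides lattices.

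Residually finite examples are of particular interest. As Margulis observed \cite{Margulis}, the finite quotients of a Kazhdan group are expanders. In the same way, $[T_n]$ gives a uniform spectral gap for the finite quotients in the degrees $1,\dotsc,n$, and it forces every finite-index subgroup to have trivial rational homology in these degrees. One may ask whether a single group can do this in all degrees:

\begin{Question}
\label{question: main}
Is there an infinite residually finite group with property $[T_\infty]$? Can it be of type $\FP_\infty(\Q)$?
\end{Question}

We know of no such group in the literature. Our main result answers both parts of Question~\ref{question: main} affirmatively. For a ring $R$, let $E_N(R)\le \GL_N(R)$ be the subgroup generated by the elementary matrices. An infinite residually finite group is \textit{hereditarily just-infinite} if every proper quotient of every finite-index subgroup is finite.

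\begin{Theorem}
\label{Theorem: main}
There is a finitely generated $\F$-algebra $R$ such that the group $\Gamma=E_3(R)$
\begin{enumerate}[\normalfont(i)]
\item is infinite, residually finite and hereditarily just-infinite;
\item has property $[T_\infty]$;
\item is of type $\FP_\infty(\Q)$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}
\label{Corollary: gap}
Every finite-index subgroup of $\Gamma$ is rationally acyclic. Moreover, fix a resolution $P_*$ of $\Q$ by finitely generated based free $\Q\Gamma$-modules. For every $q\ge 1$ there is $\varepsilon_q>0$ such that, for every unitary representation $V$, the Laplace operator on $\mathrm{Hom}_\Gamma(P_q,V)$ has spectrum in $[\varepsilon_q,\infty)$. In particular, this bound is uniform over all finite quotients of $\Gamma$.
\end{Corollary}

The proof of Theorem~\ref{Theorem: main} has two halves. The first is a higher-degree version of the theorem of Ershov and Jaikin-Zapirain \cite{EJ} that $E_N(R)$ has property (T) for every finitely generated ring $R$ and $N\ge 3$. The algebra need not be commutative or finitely presented:

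\begin{Theorem}
\label{Theorem: large rank}
Let $R$ be a finitely generated $\F$-algebra of finite stable rank such that $K_i(R)$ is a torsion group for all $i\ge 2$, and let $n\ge 1$. Then, for all sufficiently large $N$, the group $E_N(R)$ has property $[T_n]$ and is of type $\FP_{n+1}(\Q)$.
\end{Theorem}

We prove both conclusions by one induction on $n$. The coefficients are modules over the maximal $C^*$-algebra and, as in the criterion of Bieri and Eckmann \cite{BE}, products of free modules. Quillen's spectral sequence from homological stability, together with an estimate on angles between fixed subspaces, shows that every homology class comes from a corner $E_a(R)$ of bounded size (Proposition~\ref{proposition: corner}). We then transport such a class along diagonal embeddings indexed by the idempotents of $M_3(\F)$. The result is an additive function of the idempotent, and every such function is constant on idempotents of rank one (Proposition~\ref{proposition: invariant}). The use of additivity of commuting homomorphisms is familiar from the acyclicity proofs of Mather \cite{Mather} and of Baumslag, Dyer and Heller \cite{BDH}; compare \cite{BM} for a recent deduction of finiteness properties from vanishing results. The statement about idempotents is a linear relative of the Kochen--Specker theorems of Ben-Zvi, Ma and Reyes \cite{BMR}.

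The second half is the construction of a residually finite algebra $R$ which satisfies the hypotheses of Theorem~\ref{Theorem: large rank} and has finite index in $M_3(R)$. For this algebra, each group in the chain
$$E_3(R)\le E_9(R)\le E_{27}(R)\le \dotsb$$
has finite index in the next one, so $E_3(R)$ inherits the conclusions of Theorem~\ref{Theorem: large rank} for all $n$ at once. Algebras commensurable with their own matrix algebras arise from groups acting on rooted trees. They were studied by Sidki \cite{Sidki} and by Bartholdi \cite{Bartholdi}, who called them branch algebras. The identity $E_3(M_d(R))=E_{3d}(R)$ was used by Kassabov \cite{Kassabov} to build expanders of unbounded rank. We make no claim about finite presentability or about finiteness properties over $\mathbb{Z}$.

\subsection*{\textit{\textmd{Notation}}} Rings are associative and unital unless stated otherwise. We write $e_{ij}$ for the matrix units, $t_{ij}(r)=1+re_{ij}$ for the elementary matrices, and $[N]=\{1,\dotsc,N\}$. For an ideal $I$, the group $E_N(I)$ is generated by the $t_{ij}(r)$ with $r\in I$. A matrix or vector is \textit{constant} if its entries lie in $\F$. Homology is taken with coefficients in right modules, and $M_G$ denotes the coinvariants of $M$.

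\section{Kazhdan groups and elementary groups}

This section fixes the homological condition that will be proved by induction and collects the results on elementary groups that we quote.

\subsection{Kazhdan projections}

Let $G$ have property (T), let $X$ be a finite generating set, and let $C^*G$ be the maximal group $C^*$-algebra. Zero is isolated in the spectrum of $\sum_{x\in X}(x-1)^*(x-1)$. The corresponding spectral projection $p_G\in C^*G$ is the \textit{Kazhdan projection}. It acts on each unitary representation as the orthogonal projection onto the invariant vectors. By functional calculus, there are $y_x\in C^*G$ with
\begin{equation}
\label{eq: projection}
1-p_G=\sum_{x\in X}y_x(x-1).
\end{equation}
Modules over $C^*G$ will be purely algebraic. By \eqref{eq: projection}, a $G$-invariant element of a left $C^*G$-module is fixed by $p_G$. Also, for a right $C^*G$-module $M$, multiplication by $p_G$ identifies $M_G$ with $Mp_G$. In particular, taking coinvariants is exact on $C^*G$-modules.

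\subsection{A homological condition}

For a $\Q$-vector space $Y$, put
$$\Pi_Y(G):=\prod_{i\in \mathbb{N}}(Y\otimes \Q G).$$
We call a right $G$-module \textit{admissible} if it is a $C^*G$-module or is of the form $\Pi_Y(G)$. Admissible modules remain admissible when restricted to a subgroup.

For $n\ge 0$, we say that $G$ \textit{satisfies $(P_n)$} if $G$ has property (T), is of type $\FP_{n+1}(\Q)$, and $H_q(G;M)=0$ for all $1\le q\le n$ and all $C^*G$-modules $M$. Thus $(P_0)$ is just property (T).

\begin{lemma}
\label{lemma: Pn}
If $G$ satisfies $(P_n)$, then $G$ has $[T_n]$, and $H_q(G;M)=0$ for all $1\le q\le n$ and all admissible $M$.
\end{lemma}
\begin{proof}
Let $P_*$ be a free $\Q G$-resolution of $\Q$ which is finitely generated up to degree $n+1$. In these degrees $\Pi_Y(G)\otimes_G P_q=\prod_i (Y\otimes P_q)$, which gives the second claim.

The complex $C^*G\otimes_G P_*$ of free left $C^*G$-modules is exact in degrees $1,\dotsc,n$, and its zeroth homology $C^*G\,p_G$ is projective. Hence it has a $C^*G$-linear contracting homotopy in degrees $1,\dotsc,n$. Applying $\mathrm{Hom}_{C^*G}(-,V)$ gives $H^q(G;V)=0$ in these degrees for every unitary representation $V$.
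\end{proof}

Property $[T_n]$ passes to finite-index subgroups by Shapiro's lemma. It passes to finite-index overgroups because restriction is injective in characteristic zero. Type $\FP_n(\Q)$ is also invariant under both operations; see \cite{Brown}.

\subsection{Elementary groups}

Let $R$ be an $\F$-algebra and $G=E_N(R)$. Note that $G$ contains $\GL_N(\F)=E_N(\F)$, and so all permutation matrices. For $S\subseteq [N]$, let
$$G(S):=\langle t_{ij}(r)\mid i,j\notin S,\ r\in R\rangle\cong E_{N-|S|}(R).$$

\begin{proposition}[{see \cite[Theorem 1.1 and Sections 5 and 6]{EJ}}]
\label{proposition: EJ}
Let $R$ be finitely generated and $N\ge 3$. Then $G$ has property $\mathrm{(T)}$. Furthermore, there is an absolute constant $\kappa>0$ with the following property. Let $[N]=B_1\sqcup B_2\sqcup B_3$, with parts whose sizes differ by at most one, and let $V$ be a unitary representation with $V^G=0$. Then every $v\in V$ satisfies
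$$\sup\{\|gv-v\|\mid g\in G(B_1)\cup G(B_2)\cup G(B_3)\}\ge \kappa\|v\|.$$
\end{proposition}

The bound is proved in \cite{EJ} for the union of the six off-diagonal block subgroups, which is contained in the set above.

\subsection{Stable rank}

The ring $R$ has \textit{stable rank at most $s$} if, whenever $Ra_1+\dotsb+Ra_{s+1}=R$, there are $t_1,\dotsc,t_s\in R$ with $\sum_{i\le s}R(a_i+t_ia_{s+1})=R$. Finite rings have stable rank one \cite{Bass}.

Let $W_N$ be the semisimplicial set whose $k$-simplices are the sequences
$$((u_0,\varphi_0),\dotsc,(u_k,\varphi_k))$$
of columns $u_i$ and rows $\varphi_i$ of length $N$ over $R$ with $\varphi_iu_j=\delta_{ij}$. The face maps delete a term, and $G$ acts by $g(u,\varphi)=(gu,\varphi g^{-1})$. A tuple $\mathbf{i}$ of distinct elements of $[N]$ determines a simplex $\sigma_{\mathbf{i}}$, formed by the corresponding standard basis vectors and their transposes.

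\begin{proposition}
\label{proposition: stability}
Let $R$ have finite stable rank and let $n\ge 1$. For all sufficiently large $N$:
\begin{enumerate}[\normalfont(i)]
\item $W_N$ is $n$-connected;
\item for $k\le n+1$, the group $G=E_N(R)$ is transitive on the $k$-simplices, and the stabilizer of a $k$-simplex $\sigma_{\mathbf{i}}$ is $G(\mathbf{i})$;
\item if $K_i(R)$ is torsion for all $i\ge 2$, then $H_q(G;\Q)=0$ for $1\le q\le n+1$.
\end{enumerate}
\end{proposition}

Part (i) is due to Charney \cite{Charney}; see also \cite[Section 5.3]{RWW}. Part (ii) follows from Bass cancellation and from the theorem of Bass and Vaserstein that $\GL_m(R)/E_m(R)\to K_1(R)$ is bijective for large $m$; see \cite{Bass,Vaserstein}. For (iii), van der Kallen's stability theorem \cite{vdK} identifies $H_q(G;\Q)$ with $H_q(E_\infty(R);\Q)$. This group vanishes because $BE_\infty(R)^+$ is simply connected with homotopy groups $K_i(R)$, $i\ge 2$.

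\section{Higher property (T) in large rank}

Throughout this section, $R$ satisfies the hypotheses of Theorem~\ref{Theorem: large rank}. We begin with an estimate on angles and use it to move homology classes into a corner. Next we show that classes coming from a corner are invariant under the whole group. Theorem~\ref{Theorem: large rank} follows from these two facts.

\subsection{Angles between fixed subspaces}

Let $G=E_N(R)$. For $|S|\le N-3$, write $p_S\in C^*G$ for the Kazhdan projection of $G(S)$. Thus $p_S\le p_{S'}$ whenever $S\subseteq S'$.

\begin{lemma}
\label{lemma: angles}
Let $T\subseteq [N]$ with $|T|\le N-4$, let $i,j\notin T$ be distinct, and put $b=\lfloor (N-|T|)/3\rfloor$. Then
$$\|p_{T\cup\{i\}}\,p_{T\cup\{j\}}-p_T\|\le \frac{16}{\kappa^2b}.$$
\end{lemma}
\begin{proof}
After replacing $G$ by $G(T)$, we may take $T=\emptyset$. The operator vanishes on invariant vectors. So let $V$ be a unitary representation with $V^G=0$, and let $v$ and $u$ be unit vectors fixed by $G(\{i\})$ and $G(\{j\})$ respectively. We must bound $|\langle v,u\rangle|$.

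For $k\in[N]$, put $v_k:=wv$, where $w$ is a permutation sending $i$ to $k$. This does not depend on $w$, since the permutations fixing $i$ lie in $G(\{i\})$. The inner product $\rho=\langle v_k,v_l\rangle$ is therefore the same real number for all $k\ne l$. Take a partition as in Proposition~\ref{proposition: EJ}, and let $v_B$ be the average of the $v_k$ over a part $B$. Then $v_B$ is fixed by $G(B)$, and for distinct parts $B$ and $B'$ we have
$$\|v_B-v_{B'}\|^2=(1-\rho)\left(\frac1{|B|}+\frac1{|B'|}\right)\le \frac4b.$$
Hence each element of $G(B_1)\cup G(B_2)\cup G(B_3)$ moves $v_B$ by at most $4/\sqrt b$, and so $\|v_B\|\le 4/(\kappa\sqrt b)$.

Define $u_k$ and $u_B$ in the same way. As $\langle v_k,u_l\rangle=\langle v,u\rangle$ for all $k\ne l$, we obtain $|\langle v,u\rangle|=|\langle v_{B_1},u_{B_2}\rangle|\le 16/(\kappa^2b)$.
\end{proof}

\subsection{Reduction to a corner}

For a right $G$-module $M$, consider the chain complex $C_k(M):=M\otimes_G\Q[(W_N)_k]$, augmented by $C_{-1}(M):=M_G$.

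\begin{lemma}
\label{lemma: row}
Let $n\ge 1$. If $N$ is sufficiently large, then $H_n(C_*(M))=0$ for every admissible $M$.
\end{lemma}
\begin{proof}
Let first $M=\Pi_Y(G)$. For $k\le n+1$, the module $\Q[(W_N)_k]$ is finitely presented by Proposition~\ref{proposition: stability}(ii), so $C_k(M)=\prod_i(Y\otimes\Q[(W_N)_k])$. The claim now follows from Proposition~\ref{proposition: stability}(i).

Now let $M$ be a $C^*G$-module. For $-1\le k\le n+1$ and a tuple $\mathbf{i}$ of length $k+1$, the map $m\mapsto m\otimes\sigma_{\mathbf{i}}$ identifies $Mp_{\mathbf{i}}$ with $C_k(M)$. For $k\le n$, define $h\colon C_k(M)\to C_{k+1}(M)$ by
$$h(m\otimes\sigma_{\mathbf{i}}):=mp_{\mathbf{i}}\otimes\sigma_{(j,\mathbf{i})},\qquad j\notin\mathbf{i}.$$
This does not depend on $j$, because the permutations fixing $\mathbf{i}$ pointwise lie in $G(\mathbf{i})$. Conjugating by permutations shows that every $\mathbf{i}$ defines the same map $h$.

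Let $\mathbf{i}=(i_0,\dotsc,i_k)$ with $0\le k\le n$, and let $\mathbf{i}_l$ be obtained by deleting $i_l$. Fix $j\notin \mathbf{i}$, and choose permutations $w_l$ sending $\mathbf{i}$ to $(j,\mathbf{i}_l)$. Put $D:=\partial h+h\partial$. For $m\in Mp_{\mathbf{i}}$ we compute
$$(1-D)(m\otimes\sigma_{\mathbf{i}})=\sum_{l=0}^k(-1)^l\,m(1-p_{\mathbf{i}_l})\otimes\sigma_{(j,\mathbf{i}_l)}=mc\otimes\sigma_{\mathbf{i}},$$
where
$$c:=\sum_{l=0}^k(-1)^l\big(p_{\mathbf{i}}\,p_{(j,\mathbf{i}_l)}-p_{\mathbf{i}_l}\big)w_l\in p_{\mathbf{i}}\,C^*G\,p_{\mathbf{i}}.$$
By Lemma~\ref{lemma: angles}, we have $\|c\|<1$ once $N$ is large in terms of $n$. Then $p_{\mathbf{i}}-c$ is invertible in $p_{\mathbf{i}}\,C^*G\,p_{\mathbf{i}}$, so $D$ is bijective in degrees $0,\dotsc,n$. If $z$ is an $n$-cycle, then so is $D^{-1}z$, since $D$ commutes with $\partial$. Therefore $z=\partial hD^{-1}z$.
\end{proof}

\begin{proposition}
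\label{proposition: corner}
Let $n\ge1$, and suppose that $E_N(R)$ satisfies $(P_{n-1})$ for all large $N$. Then, for every sufficiently large $a$, every $N\ge a$ and every admissible $E_N(R)$-module $M$, the map
$$H_n(E_a(R);M)\longrightarrow H_n(E_N(R);M)$$
is surjective.
\end{proposition}
\begin{proof}
It is enough to pass from $N-1$ to $N$ for large $N$. Consider the spectral sequence of the action of $G=E_N(R)$ on $W_N$; see \cite[Chapter VII]{Brown}. By Proposition~\ref{proposition: stability}, it converges to $H_n(G;M)$ in total degree $n$, and
$$E^1_{k,q}=H_q(G([k+1]);M)\quad\text{for }k\le n+1.$$
These groups vanish for $0<q<n$ by Lemma~\ref{lemma: Pn}, and $E^2_{n,0}=0$ by Lemma~\ref{lemma: row}. Thus $H_n(G(\{1\});M)\to H_n(G;M)$ is surjective. Finally, $G(\{1\})$ is conjugate in $G$ to $E_{N-1}(R)$.
\end{proof}

\subsection{Diagonal embeddings}

Fix $n\ge 1$, let $A$ be one of the functors $G\mapsto C^*G$ and $G\mapsto \Pi_Y(G)$, and put
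$$\Omega(G):=H_n(G;A(G)).$$
This is a functor on groups, and it vanishes on the trivial group. Left multiplication on $A(G)$ makes $\Omega(G)$ a left $G$-module. Let $c_g$ denote conjugation by $g\in G$. Since the pair $(c_g,\,m\mapsto mg^{-1})$ acts trivially on homology, we have
\begin{equation}
\label{eq: conjugation}
(c_g)_*z=gz\quad\text{for all }z\in\Omega(G).
\end{equation}

\begin{lemma}
\label{lemma: additive}
Let $H$ satisfy $(P_{n-1})$, and let $f_1,f_2\colon H\to G$ be homomorphisms with commuting images. Then their pointwise product satisfies $(f_1f_2)_*=(f_1)_*+(f_2)_*$ on $\Omega(H)$.
\end{lemma}
\begin{proof}
Let $H_1$ and $H_2$ be copies of $H$, and put $M=A(H_1\times H_2)$. We claim that the two projections induce an injection
$$\Omega(H_1\times H_2)\longrightarrow\Omega(H_1)\oplus\Omega(H_2).$$
Let $X$ be a finite generating set of $H_1$. The maps given by the elements $x-1$ and by the projection onto $H_2$ form a sequence
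$$M^X\longrightarrow M\longrightarrow A(H_2)\longrightarrow 0,$$
which is split exact over $H_2$. For $A=C^*$, this follows from \eqref{eq: projection} for $H_1$ and the identification $Mp_{H_1}=C^*H_2$. For $A=\Pi_Y$, the sequence arises by applying an additive functor to the exact sequence of vector spaces $(\Q H_1)^X\to\Q H_1\to\Q\to0$. Hence the projection onto $H_2$ induces an isomorphism $H_n(H_2;M)_{H_1}\cong\Omega(H_2)$. By symmetry, $M_{H_2}=A(H_1)$.

Now $H_q(H_2;M)=0$ for $0<q<n$. The Lyndon--Hochschild--Serre spectral sequence therefore gives an exact sequence
$$H_n(H_2;M)_{H_1}\longrightarrow\Omega(H_1\times H_2)\longrightarrow\Omega(H_1),$$
and the claim follows.

Let $\delta,\iota_1,\iota_2\colon H\to H_1\times H_2$ be the diagonal and the two inclusions. For $z\in\Omega(H)$, both $\delta_*z$ and $(\iota_1)_*z+(\iota_2)_*z$ project to $(z,z)$, so they are equal. Now apply the homomorphism $(h_1,h_2)\mapsto f_1(h_1)f_2(h_2)$.
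\end{proof}

The next lemma uses that the matrices have characteristic $2$ while the coefficients have characteristic $0$.

\begin{lemma}
\label{lemma: idempotents}
Let $\psi$ be a function from the idempotents of $M_3(\F)$ to a $\Q$-vector space such that $\psi(e+e')=\psi(e)+\psi(e')$ whenever $ee'=e'e=0$. Then $\psi$ is constant on the idempotents of rank one.
\end{lemma}
\begin{proof}
These idempotents are the products $v\varphi$ of a column $v$ and a row $\varphi$ with $\varphi v=1$. Fix $\varphi$ and a non-zero $w\in\ker\varphi$. For $\varphi v=1$, put
$$d(v):=\psi((v+w)\varphi)-\psi(v\varphi).$$
If $\chi$ is a row with $\chi v=0$ and $\chi w=1$, then
$$v\varphi+w\chi=(v+w)\varphi+w(\chi+\varphi),$$
and each side is a sum of two orthogonal idempotents. Thus $d(v)=\psi(w\chi)-\psi(w(\chi+\varphi))$.

If $u\in\ker\varphi\setminus\{0,w\}$, then $v,u,w$ is a basis, so one row $\chi$ serves for both $v$ and $v+u$. Hence $d(v)=d(v+u)$. Using this for $u$ and then for $u+w$, we get
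$$d(v)=d(v+w)=-d(v),$$
so $d=0$. Therefore $\psi(v\varphi)$ does not depend on $v$ when $\varphi$ is fixed. By transposition, it does not depend on $\varphi$ when $v$ is fixed. Any two non-zero rows take the value $1$ on a common column, which finishes the proof.
\end{proof}

\begin{proposition}
\label{proposition: invariant}
Suppose that $H=E_a(R)$ satisfies $(P_{n-1})$, and let $G=E_N(R)$ with $N\ge 3a$. Then the image of $\Omega(H)\to\Omega(G)$ consists of $G$-invariant elements.
\end{proposition}
\begin{proof}
For an idempotent $e\in M_3(\F)$, define a homomorphism
$$f_e\colon H\longrightarrow \GL_{3a}(R)\le\GL_N(R),\qquad f_e(h):=e\otimes h+(1-e)\otimes 1.$$
Its image lies in $G$, since $e$ is conjugate to a diagonal idempotent by a constant matrix. If $e$ and $e'$ are orthogonal, then $f_e$ and $f_{e'}$ have commuting images and $f_{e+e'}=f_ef_{e'}$.

Let $z\in\Omega(H)$. By Lemmas~\ref{lemma: additive} and~\ref{lemma: idempotents}, the class $z':=(f_e)_*z$ is the same for all $e$ of rank one. The three diagonal idempotents of rank one give the inclusions of $H$ on three disjoint sets $S_1,S_2,S_3\subseteq[N]$ of coordinates, the first being the standard inclusion. The group $G(S_k)$ centralizes the image of the $k$th inclusion, so it fixes $z'$ by \eqref{eq: conjugation}. Any two coordinates avoid one of the sets $S_k$, so these three groups generate $G$.
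\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{Theorem: large rank}]
By Lemma~\ref{lemma: Pn}, it suffices to show that $E_N(R)$ satisfies $(P_n)$ for all large $N$. For $n=0$ this is Proposition~\ref{proposition: EJ}. Let $n\ge 1$ and assume the statement for $n-1$. Choose $a$ as in Proposition~\ref{proposition: corner} such that $H=E_a(R)$ satisfies $(P_{n-1})$. Let $N\ge 3a$ be so large that $G=E_N(R)$ satisfies $(P_{n-1})$ and $H_n(G;\Q)=H_{n+1}(G;\Q)=0$.

\smallskip
\textit{Modules over $C^*G$.} By Proposition~\ref{proposition: invariant} and \eqref{eq: projection}, the image of $H_n(H;C^*H)$ in $H_n(G;C^*G)$ is fixed by $p_G$. It therefore lies in
$$H_n(G;p_G\,C^*G)=H_n(G;\CC)=0.$$
Let $M$ be a $C^*G$-module. By $(P_{n-1})$ and the exactness of coinvariants, $H_n(H;-)$ preserves surjections of $C^*H$-modules. So $H_n(H;M)$ is spanned by the images of $H_n(H;C^*H)$ under the maps $y\mapsto my$ with $m\in M$. These maps factor through $C^*G$, so $H_n(H;M)\to H_n(G;M)$ is zero. It is also surjective, and hence $H_n(G;M)=0$.

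\smallskip
\textit{Finiteness.} Let $P_*$ be a free $\Q G$-resolution of $\Q$ which is finitely generated up to degree $n$, and put $Z:=\ker(P_n\to P_{n-1})$. We must show that $Z$ is finitely generated. The $n$-cycles of $\Pi_Y(G)\otimes_GP_*$ are the sequences in $Y\otimes Z$. Such a sequence is a boundary precisely when all its terms lie in $Y\otimes Z'$ for one finitely generated submodule $Z'\le Z$. The left action of $G$ on homology comes from its action on $Z$.

Enumerate the countable module $Z$ as a sequence $(z_i)$, and let $\omega\in H_n(G;\Pi_\Q(G))$ be its class. Let $Y\le \Q G$ be the span of a set of representatives for $G/H$. Then $\Pi_\Q(G)=\Pi_Y(H)$ as $H$-modules, and this identification factors as
$$\Pi_Y(H)\longrightarrow\Pi_Y(G)\xrightarrow{\ \mu\ }\Pi_\Q(G),\qquad \mu(y\otimes g)=yg.$$
By Propositions~\ref{proposition: corner} and~\ref{proposition: invariant}, we have $\omega=\mu_*\omega'$ for a $G$-invariant class $\omega'\in H_n(G;\Pi_Y(G))$. Represent $\omega'$ by a sequence $(z_i')$ in $Y\otimes Z$.

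Invariance gives a finitely generated submodule $Z_0\le Z$ such that $(x-1)z_i'\in Y\otimes Z_0$ for all $i$ and all $x$ in a finite generating set of $G$. Hence $z_i'\in Y\otimes Z_1$, where $Z_1$ is the submodule with $Z_1/Z_0=(Z/Z_0)^G$. On cycles, $\mu$ is given by $y\otimes z\mapsto yz$, so $\mu_*\omega'$ is represented by a sequence in $Z_1$. Comparing with $(z_i)$, we find that $Z=Z_1+Z_2$ for some finitely generated submodule $Z_2$.

Thus $G$ acts trivially on $Z/(Z_0+Z_2)$, which is therefore a quotient of $Z_G$. The kernel of $Z_G\to(P_n)_G$ is $H_{n+1}(G;\Q)=0$, so $Z_G$ is finite-dimensional. It follows that $Z$ is finitely generated.
\end{proof}

\section{Elementary groups over a branch algebra}

We now define the algebra $R$ and verify the hypotheses of Theorem~\ref{Theorem: large rank} for it. We then describe the normal subgroups of the finite-index subgroups of $E_3(R)$ and prove Theorem~\ref{Theorem: main}.

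\subsection{The algebra}

Let $L$ be the $\F$-vector space with basis $\delta_0,\delta_1,\delta_2,\dotsc$, and let $e_0,e_1,e_2$ be the standard basis of $\F^3$. We identify $L$ with $\F^3\otimes L$ via $\delta_{3m+i}=e_i\otimes\delta_m$. This identifies $\mathrm{End}(L)$ with $M_3(\mathrm{End}(L))$ and, after $k$ steps, with $M_{3^k}(\mathrm{End}(L))$. We refer to the resulting matrix of an endomorphism as its matrix \textit{at level $k$}.

Let $B\le M_3(\F)$ be the six-dimensional space of matrices $b$ with $be_0=0$. We regard $b\in B$ as the endomorphism $b\otimes 1$, so that $b\delta_0=0$. For $b\in B$, define $x_b\in\mathrm{End}(L)$ by $x_b\delta_0=0$ and
\begin{equation}
\label{eq: recursion}
x_b=\begin{pmatrix}0&0&0\\ x_b&0&0\\ b&0&0\end{pmatrix}=e_{10}\otimes x_b+e_{20}\otimes b.
\end{equation}
This determines $x_b\delta_m$ by induction on $m$, and $x_b$ is linear in $b$.

Let $J$ be the non-unital algebra generated by all $b$ and $x_b$, and put
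$$R:=\F\oplus J.$$
The sum is direct because $J$ annihilates $\delta_0$. The algebra $R$ is generated by twelve elements.

\begin{lemma}
\label{lemma: branch}
We have $J^2=J$ and $M_3(J)\subseteq J\subseteq R\subseteq M_3(R)$.
\end{lemma}
\begin{proof}
The element $f=e_{11}+e_{22}\in B$ satisfies $bf=b$ and $fx_b=x_b$, so $J^2=J$. The last inclusion holds on the generators.

For the first inclusion, note that $e_{11}x_b=e_{10}\otimes x_b$ and $e_{12}x_b=e_{10}\otimes b$ lie in $J$. We may multiply these on the left by $e_{i1}\in B$ for any $i$, and on the right by $e_{0j}\in B$ for $j\neq 0$. Hence $e_{ij}\otimes r\in J$ for all $i,j$ and every generator $r$ of $J$. The elements $r$ with this property are closed under sums and products, so $M_3(J)\subseteq J$.
\end{proof}

Put $J_k:=M_{3^k}(J)$. By Lemma~\ref{lemma: branch}, these form a descending chain with
$$J_k\subseteq R\subseteq M_{3^k}(R)=M_{3^k}(\F)\oplus J_k.$$
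Thus $R=R_k\oplus J_k$, where $R_k$ is a finite algebra of constant matrices. When the level $k$ is understood, we write $r=\bar r+r'$ for this decomposition. The map $r\mapsto\bar r$ is a ring homomorphism.

The ideal $J_k$ is non-zero and annihilates $\delta_m$ for $m<3^k$. Hence $\bigcap_kJ_k=0$, and $R$ is infinite and residually finite.

\subsection{Stable rank}

We say that a square matrix over $R$ of size $d$ has \textit{width at most $w$} if there are spaces $U$ of constant columns and $\Phi$ of constant rows, both of dimension at most $w$, such that the columns of the matrix lie in $U\otimes R$ and its rows lie in $R\otimes\Phi$.

\begin{lemma}
\label{lemma: width}
For each $r\in R$, the width of $r'$ at level $k\ge 1$ is bounded independently of $k$.
\end{lemma}
\begin{proof}
We have $b'=0$, and $x_b'$ has at most two non-zero entries by \eqref{eq: recursion}. Width is subadditive under sums. Moreover
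$$(rs)'=\bar rs'+r's=rs'+r'\bar s.$$
The first expression controls the columns and the second controls the rows. So the width of $(rs)'$ is at most the sum of the widths of $r'$ and $s'$.
\end{proof}

\begin{proposition}
\label{proposition: stable rank}
The algebra $R$ has stable rank at most $2$.
\end{proposition}
\begin{proof}
Let $Ra_1+Ra_2+Ra_3=R$. We work at a level $k$ and put $d=3^k$. Below, \textit{bounded} means bounded independently of $k$.

The finite ring $R_k$ has stable rank one. So there are $y_1,y_2,y_3\in R_k$, with $y_1$ a unit, such that $\sum_iy_i\bar a_i=1$. Put
$$a:=y_1a_1+y_2a_2+y_3a_3=1+c.$$
Then $c=\sum_iy_ia_i'\in J_k$ has bounded width. Since $y_1$ is a unit, there are $b_1,b_2,b_3\in R$ with $b_1a+b_2a_2+b_3a_3=1$.

Choose a constant idempotent $e$ of bounded rank with $ec=c$. Then $(1-e)a=1-e$. Choose a subspace $U\le\F^d$ of bounded dimension such that the columns of $a_2'$ and of $\bar a_2e$ lie in $U\otimes R$. If $k$ is large, then $\dim U+\operatorname{rank}e\le d$, so there are $u,v\in M_d(\F)$ with $vU=0$ and $vu=e$. Set
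$$t:=ucb_3\in J_k\subseteq R.$$

Let $\mathfrak L$ be the left ideal of $M_d(R)$ generated by $a$ and $a_2+ta_3$. We have
$$v(a_2+ta_3)=v\bar a_2(1-e)a+cb_3a_3,$$
so $cb_3a_3\in\mathfrak L$. It follows in turn that $\mathfrak L$ contains $a_2$, then $c=cb_1a+cb_2a_2+cb_3a_3$, and then $1=a-c$.

Write $1=z_1a+z_2(a_2+ta_3)$ with $z_1,z_2\in M_d(R)$. Multiplying on the left by $c$ and using $cz_i\in J_k\subseteq R$, we see that $c$, and hence $1=a-c$, lies in $Ra+R(a_2+ta_3)$. Finally,
$$a=y_1(a_1+t_1a_3)+y_2(a_2+ta_3),\qquad\text{where } t_1:=y_1^{-1}(y_3-y_2t).$$
Therefore $R(a_1+t_1a_3)+R(a_2+ta_3)=R$.
\end{proof}

\subsection{Contraction}

Let $\mathcal A$ be the free $\F$-algebra on the vector space $B\oplus B$, graded by word length, and let $\mathcal A_+$ be its augmentation ideal. We write $\beta_b$ and $\xi_b$ for the elements of the two copies of $B$. Let $\pi\colon\mathcal A\to R$ send $\beta_b$ to $b$ and $\xi_b$ to $x_b$. The inclusion $R\subseteq M_3(R)$ lifts to the homomorphism
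$$\theta\colon\mathcal A\longrightarrow M_3(\mathcal A),\qquad \theta(\beta_b)=b\otimes 1,\quad\theta(\xi_b)=e_{10}\otimes\xi_b+e_{20}\otimes\beta_b,$$
which we iterate entrywise. Let $\mathcal N\le\mathcal A$ be the subspace of elements of degree at most one.

\begin{lemma}
\label{lemma: contraction}
The following hold:
\begin{enumerate}[\normalfont(i)]
\item if $\alpha\in\ker\pi$, then $\theta^k(\alpha)=0$ for some $k$;
\item if $0\ne r\in R$, then $JrJ\supseteq J_k$ for some $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first claim that, for any $\alpha\in\mathcal A$, the entries of $\theta^k(\alpha)$ lie in $\mathcal N$ for all large $k$. Since $\theta(\mathcal N)\subseteq M_3(\mathcal N)$, it suffices to find one such $k$ for each monomial. We use induction on the number $\ell$ of letters $\xi$ in the monomial. The entries of its image under $\theta$ are sums of monomials of length $\ell$, which settles the case $\ell\le1$. If $\ell\ge2$, each of these monomials either has fewer than $\ell$ letters $\xi$, or is annihilated by $\theta$ because $\theta(\xi_b)\theta(\xi_c)=0$. This proves the claim.

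Next, let $\nu=\lambda+\beta_b+\xi_c\in\mathcal N$ be non-zero. We show that some entry of $\pi(\nu)$ equals $1$ at level one or two. At level one, $x_c$ is supported in the positions $(1,0)$ and $(2,0)$, where the constant matrix $\lambda+b$ vanishes. If $(\lambda,b)\ne(0,0)$, then $\lambda+b\ne0$, and this gives an entry $1$. Otherwise $c\neq 0$ is an entry at level one, and it gives an entry $1$ at level two.

In particular $\pi$ is injective on $\mathcal N$, so the claim yields (i). It also follows that each $r\ne0$ has an entry $1$ at some level $k$. Then $JrJ\supseteq J_krJ_k\supseteq M_{3^k}(J^2)=J_k$, which is (ii).
\end{proof}

\begin{proposition}
\label{proposition: K-theory}
The group $K_i(R)$ is torsion for every $i\ge1$.
\end{proposition}
\begin{proof}
The preimage of $R$ under $\pi\colon M_{3^k}(\mathcal A)\to M_{3^k}(R)$ is
$$\mathcal A_k:=R_k\oplus M_{3^k}(\mathcal A_+).$$
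The map $\theta$ sends $\mathcal A_k$ to $\mathcal A_{k+1}$, compatibly with the surjections onto $R$, whose kernels are $M_{3^k}(\ker\pi)$. By Lemma~\ref{lemma: contraction}(i), we have $R=\varinjlim\mathcal A_k$. Since $K$-theory commutes with direct limits, it suffices to show that $K_i(\mathcal A_k)\otimes\Q=0$.

By a theorem of Weibel \cite{Weibel}, the kernel $NK_i(S)$ of evaluation at zero $K_i(S[\tau])\to K_i(S)$ is a $2$-group for every $\F$-algebra $S$. Hence evaluation at $0$ and evaluation at $1$ induce the same map on rational $K$-theory. The algebra $\mathcal A_k$ is graded, with $R_k$ in degree zero. Composing the two evaluations with the homomorphism $\mathcal A_k\to\mathcal A_k[\tau]$ which multiplies the degree $j$ part by $\tau^j$, we see that the identity of $K_i(\mathcal A_k)\otimes\Q$ factors through $K_i(R_k)\otimes\Q$. The latter vanishes because $R_k$ is finite; see \cite[Section IV.1]{Kbook}.
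\end{proof}

\subsection{Normal subgroups}

For $k\ge0$, put
$$\Gamma_k:=E_{3^{k+1}}(R)\quad\text{and}\quad\Lambda_k:=E_{3^{k+1}}(J),$$
so that $\Gamma=\Gamma_0$. The inclusion $R\subseteq M_3(R)$ turns elementary matrices into block elementary matrices, and so embeds $\Gamma_k$ in $\Gamma_{k+1}$.

\begin{lemma}
\label{lemma: chain}
The subgroup $\Lambda_k$ is normal and of finite index in $\Gamma_k$, and $E_{3^{k+1}}(J_l)=\Lambda_{k+l}$ for all $l\ge0$. Consequently, all the inclusions
$$\dotsb\le\Lambda_1\le\Lambda_0\le\Gamma_0\le\Gamma_1\le\dotsb$$
have finite index.
\end{lemma}
\begin{proof}
We use the relation $[t_{ij}(r),t_{jm}(s)]=t_{im}(rs)$ for distinct $i,j,m$. For $a\in J$, the conjugate of $t_{ij}(a)$ by $t_{pq}(r)$ lies in $\Lambda_k$ whenever $(p,q)\ne(j,i)$. Since $J=J^2$, the matrix $t_{ij}(a)$ is a product of commutators $[t_{im}(a'),t_{mj}(a'')]$ with $a',a''\in J$, so the same holds for $(p,q)=(j,i)$. Hence $\Lambda_k$ is normal. As $R=\F\oplus J$, we get $\Gamma_k=\Lambda_k\,E_{3^{k+1}}(\F)$, so the index is finite.

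The group $E_{3^{k+1}}(J_l)$ is generated by those generators of $\Lambda_{k+l}$ whose two indices lie in different blocks of size $3^l$. The remaining generators are products of commutators of these, again because $J=J^2$.
\end{proof}

The following proof is a matrix form of the double commutator argument for branch groups; compare \cite{Grigorchuk}.

\begin{proposition}
\label{proposition: just-infinite}
If $1\ne\Delta\le\Gamma$ is normalized by a finite-index subgroup of $\Gamma$, then $\Delta$ contains some $\Lambda_k$.
\end{proposition}
\begin{proof}
We start with an observation. \textit{If a subgroup of $\Gamma_k$ is normalized by $\Lambda_k$ and contains $t_{pq}(s)$ with $s\ne0$, then it contains $\Lambda_{k+l}$ for some $l$.} Indeed, put $I=JsJ$. Taking two commutators with generators of $\Lambda_k$, we find that the subgroup contains $t_{ij}(I)$ for some pair $(i,j)$. Since $JI=I=IJ$, further commutators give all pairs. Now apply Lemmas~\ref{lemma: contraction}(ii) and~\ref{lemma: chain}.

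As $R$ is infinite, every finite-index normal subgroup of $\Gamma$ contains some $t_{12}(s)\ne1$. By the observation, $\Delta$ is therefore normalized by $\Lambda_k$ for all large $k$.

Fix $1\ne g\in\Delta$, and view $g$ as a matrix in $\Gamma_k$, of size $N=3^{k+1}$. By Lemma~\ref{lemma: width}, the matrices $g$ and $g^{-1}$ differ from constant matrices by matrices over $J$ whose width is bounded independently of $k$.

Suppose that $g$ commutes with all $t_{ij}(a)$, $a\in J$. Then $g_{pi}a=0$ for $p\ne i$, and $g_{ii}a=ag_{jj}$ for $i\ne j$. By Lemma~\ref{lemma: contraction}(ii), $rJ=0$ implies $r=0$. So $g$ is diagonal, with all diagonal entries equal to some $r\in R$. If $r\notin\F$, the non-constant part of $g$ has width $N$. For large $k$ this forces $g=1$, a contradiction.

So, for large $k$, there is $t=t_{ij}(a)\in\Lambda_k$ such that $h:=gtg^{-1}t^{-1}\in\Delta$ is non-trivial. The matrix $gtg^{-1}-1$ is the product of the $i$th column of $g$, the element $a$ and the $j$th row of $g^{-1}$. Hence $h-1$ has bounded width, with associated spaces $U$ and $\Phi$, say. Choose a decomposition $\F^N=V_1\oplus V_2$ with $U\le V_1$, $\Phi V_2=0$ and $\dim V_1\le\dim U+\dim\Phi$. We take $k$ so large that $m:=\dim V_1\le N-2$.

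Constant invertible matrices lie in $\Gamma_k$, so they normalize every $\Lambda_{k+l}$. We may therefore conjugate $\Delta$ by such a matrix and assume that $h-1$ is supported in the upper left $m\times m$ block. Let $r=(h-1)_{pq}$ be a non-zero entry, and choose $a',a''\in J$ with $a'ra''\ne0$. The commutator of $h$ with $t_{qN}(a'')$ differs from the identity only in the last column, where it has the $q$th column of $(h-1)a''$. Its commutator with $t_{N-1,p}(a')$ is $t_{N-1,N}(a'ra'')$, which thus lies in $\Delta$. The observation completes the proof.
\end{proof}

\subsection{Kazhdan's property in every degree}

\begin{proof}[Proof of Theorem~\ref{Theorem: main}]
The algebra $R$ is infinite and residually finite, so the same is true of $\Gamma=E_3(R)$. By Proposition~\ref{proposition: just-infinite} and Lemma~\ref{lemma: chain}, the group $\Gamma$ is hereditarily just-infinite.

Let $n\ge1$. By Propositions~\ref{proposition: stable rank} and~\ref{proposition: K-theory}, Theorem~\ref{Theorem: large rank} applies to $R$. So $\Gamma_k$ has $[T_n]$ and is of type $\FP_{n+1}(\Q)$ for some $k$. By Lemma~\ref{lemma: chain}, the group $\Gamma$ has finite index in $\Gamma_k$, and hence has both properties too. As $n$ was arbitrary, $\Gamma$ has $[T_\infty]$ and is of type $\FP_\infty(\Q)$.
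\end{proof}

\begin{proof}[Proof of Corollary~\ref{Corollary: gap}]
Finite-index subgroups of $\Gamma$ have $[T_\infty]$, and the trivial representation gives the first claim. For the second, let $V$ be the direct sum of all cyclic unitary representations of $\Gamma$, up to equivalence. The complex of Hilbert spaces $\mathrm{Hom}_\Gamma(P_*,V)$ is exact in all positive degrees. Its differentials therefore have closed range, and its Laplace operator is invertible in each degree $q\ge1$. Every unitary representation is a direct sum of cyclic ones, so the resulting lower bound $\varepsilon_q$ holds for all of them.
\end{proof}

\end{document}
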